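# The structure of motives with modulus in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, we determine the category of motives with modulus of Kahn, Miyazaki, Saito and Yamazaki. It is obtained by gluing Voevodsky's category, along Hodge cohomology, to an explicit category of linear algebra. We deduce a formula for the morphisms between motives of modulus pairs, and the cancellation theorem. The additive parts of Ivorra and Yamazaki's mixed Hodge structures with modulus, formed with absolute differentials, are exactly the non-homotopy-invariant part of motivic homology with modulus.

## 1. Introduction

Let $k$ be a field of characteristic zero. A *modulus pair* $\mathcal X=(X,D)$ is a separated $k$-scheme of finite type with an effective Cartier divisor, such that $X^\circ=X\setminus|D|$ is smooth. It is *snc* if $X$ is smooth and $|D|$ has simple normal crossings.

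From the proper pairs, Kahn, Miyazaki, Saito and Yamazaki [KMSY3] built a triangulated category $\mathbf{MDM}^{\rm eff}_{\rm gm}$. It has a functor $\omega:M(\mathcal X)\mapsto M(X^\circ)$ to Voevodsky's category $\mathbf{DM}^{\rm eff}_{\rm gm}$, with a fully faithful right adjoint $\iota$.

Ivorra and Yamazaki [IY] introduced a Hodge-theoretic counterpart. A mixed Hodge structure with modulus is an ordinary mixed Hodge structure glued to linear data. In geometric cases, these data come from truncated logarithmic de Rham complexes supported on the divisor. They left open the relation with the cycle-theoretic side. We prove that the category of motives itself has this form.

### Previous results

- Morphisms into $M(Y,E)$, with $(Y,E)$ proper snc, are known when $E$ is empty [KMSY3] or reduced [Ma1]. They then agree with Voevodsky's groups. For general $E$, [KMSY3] expresses them through a derived Suslin complex, which is not evaluated there.
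- Matsumoto [Ma2] recently proved that $\omega$ is an equivalence with $\mathbb Z/n$-coefficients. So everything new in $\mathbf{MDM}$ is uniquely divisible.
- Hodge cohomology with poles along the modulus is representable, by Kelly–Miyazaki [KM] and Koizumi [Ko]; see also [KMS].
- Rülling and Yamazaki [RY] computed the Suslin homology with modulus of relative curves. The zeroth homology sheaves of tensor products of $\mathbb G_a$ and $\mathbb G_m$ were computed in [RSY] and [HS].
- Merici and Saito [MS] proved cancellation for reciprocity sheaves.

To my knowledge, the kernel of $\omega$ had not been determined, and cancellation in $\mathbf{MDM}^{\rm eff}$ was open.

### New results

All differential forms are absolute, that is, over $\mathbb Q$. We write $\log D$ for logarithmic poles along $|D|$. Put $\mathbb I=\mathbb Q\cap(0,1)$. For $\lambda\in\mathbb I$ and $q\ge0$, define a sheaf on snc pairs by
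$$\Omega^q_\lambda(X,D)=\Gamma\bigl(X,\Omega^q_X(\log D)(\lfloor\lambda D\rfloor)\bigr).$$

Let $\mathbf A$ be the abelian category of functors from the ordered set $\mathbb I$ to non-negatively graded dg modules over the de Rham algebra $\Omega_k^\bullet$. In its derived category $D(\mathbf A)$, the de Rham grading is separate from the cohomological one.

Let $\Pi_{q,\lambda}\in\mathbf A$ be freely generated by one element of degree $q$ at $\lambda$. These objects are projective, and we write $\operatorname{Perf}(\mathbf A)\subset D(\mathbf A)$ for the thick subcategory they generate. Hodge cohomology defines a contravariant functor
$$\rho(M)=\operatorname{RHom}(M,\Omega^\bullet_\bullet)\in D(\mathbf A).$$

**Theorem A.**

1. *The sheaves $\Omega^q_\lambda$ belong to $\mathbf{MDM}^{\rm eff}_{\rm gm}$, and $\Omega^q_\lambda(1)[1]\cong\Omega^{q+1}_\lambda$.*
2. *They generate, as a thick subcategory, the kernel $\mathcal N$ of $\omega:\mathbf{MDM}^{\rm eff}_{\rm gm}\to\mathbf{DM}^{\rm eff}_{\rm gm}$.*
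3. *The functor $\rho$ is an anti-equivalence from $\mathcal N$ to $\operatorname{Perf}(\mathbf A)$. Moreover $\operatorname{RHom}(M,N)=\operatorname{RHom}(\rho N,\rho M)$ for all $N\in\mathcal N$ and all $M$.*

*Consequently, $\mathbf{MDM}^{\rm eff}_{\rm gm}$ is equivalent, as a stable $\infty$-category, to the category of triples*
$$\bigl(M_0\in\mathbf{DM}^{\rm eff}_{\rm gm},\quad C\in\operatorname{Perf}(\mathbf A)^{\rm op},\quad C[-1]\to\rho(\iota M_0)\text{ in }D(\mathbf A)\bigr).$$

**Theorem B.** *Let $\mathcal X=(X,D)$ and $\mathcal Y=(Y,E)$ be snc pairs, with $Y$ proper and connected of dimension $n$. Put*
$$\mathcal J=\sum_{\lambda\in\mathbb I}\mathcal O_X(\lfloor\lambda D\rfloor)\otimes_k\frac{\mathcal O_Y(-\lceil\lambda E\rceil)}{\mathcal O_Y(-E)}\ \subset\ \mathcal O_X(D)\otimes_k\mathcal O_E ,$$
*where $\otimes_k$ is the external product on $X\times Y$. For $r,s\ge0$ put*
$$\mathcal K=\Omega^{<n+r-s}_{X\times Y}(\log(D+E))\otimes\mathcal J.$$
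*There is a long exact sequence*
$$\cdots\to \mathbb H^{2n-2+i}(X\times Y,\mathcal K)\to \operatorname{Hom}\bigl(M(\mathcal X)(s),M(\mathcal Y)(r)[i]\bigr)\to\operatorname{Hom}_{\mathbf{DM}}\bigl(M(X^\circ)(s),M(Y^\circ)(r)[i]\bigr)\to\cdots$$

**Corollary C (cancellation).** *The Tate twist is fully faithful on $\mathbf{MDM}^{\rm eff}$.*

To compare with [IY], put
$$H^j(Y|E,\mathbb Z(m))=\operatorname{Hom}\bigl(\mathbb Z(n)[2n],M(\mathcal Y)(m)[j]\bigr),$$
$$H^{j,m}_{\rm add}(Y,E)=\mathbb H^{j-1}\Bigl(Y,\Omega_Y^{<m}(\log E)\otimes\frac{\mathcal O(-E_{\rm red})}{\mathcal O(-E)}\Bigr).$$
The second formula is the definition of the additive part in [IY, §4], with absolute forms. If $k\subset\mathbb C$ is algebraic over $\mathbb Q$, it gives their space after tensoring with $\mathbb C$. The case $X=\operatorname{Spec}k$ of Theorem B, with Poincaré duality in $\mathbf{DM}$, reads as follows.

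**Corollary D.** *There is a long exact sequence*
$$\cdots\to H^{j-1,m}_{\rm add}(Y,E)\to H^j(Y|E,\mathbb Z(m))\to H^j_c(Y^\circ,\mathbb Z(m))\to H^{j,m}_{\rm add}(Y,E)\to\cdots$$

All these statements have integral coefficients. We make no claim about the higher Chow groups with modulus of [BS], whose comparison with $\mathbf{MDM}$ is a separate problem.

### Method

We first show that rational motives can be computed on valuation rings (§3). There, Newton polygons give the motives of compactified line bundles (§4). Computing the cotangent complex of $\Omega^0_\lambda$ in two ways identifies its Tate twists (§5). Generation is proved for toric pairs by convex geometry, and then in general by a simplicial resolution (§6).

The relation between transfers and $h$-descent behind §3 goes back to Suslin and Voevodsky. Truncated polynomials are used in related ways in [RY] and [Ma2], and rational multiplicities in [Ko] and [KMS].

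## 2. Conventions and cited results

We use stable $\infty$-categories. Put $\mathcal X\otimes\mathcal Y=(X\times Y,D\times Y+X\times E)$ and $\square=(\mathbf P^1,\infty)$.

**(K1)** Let $\mathcal M=\underline{\mathbf M}\mathbf{DM}^{\rm eff}$. It is the quotient of the derived category of presheaves with transfers on all modulus pairs by two families of complexes: the complexes $\mathcal X\otimes\square\to\mathcal X$, and the Mayer–Vietoris complexes of Nisnevich squares of $X$, with pulled-back divisors. It is symmetric monoidal and compactly generated by the $M(\mathcal X)$. The localizing and thick subcategories generated by proper pairs are $\mathbf{MDM}^{\rm eff}$ and $\mathbf{MDM}^{\rm eff}_{\rm gm}$ [KMSY3, 3.3.1, 5.2.2]. Morphisms of motives are taken in $\mathcal M$. We write $\mathcal M_{\mathbb Q}$ for the full subcategory of uniquely divisible objects.

**(K2)** A proper modification $p:X'\to X$ that is an isomorphism over $X^\circ$ gives an isomorphism $(X',p^*D)\cong(X,D)$. So every pair is isomorphic to an snc pair. The Mayer–Vietoris localization of a Nisnevich sheaf with transfers $F$ has value $\operatorname{colim}_pR\Gamma(X'_{\rm Nis},F)$ on $\mathcal X$ ([KMSY1]; [KMSY3, §4]).

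**(K3)** The functor $\omega:\mathcal M\to\mathbf{DM}^{\rm eff}$ is monoidal. Its right adjoint $\iota$ is fully faithful and preserves sums. For a proper snc pair with $D$ reduced, $M(X,D)=\iota M(X^\circ)$ ([KMSY3, §6.1, 6.3.1]; [Ma1, 7.1]). Thus $\iota$ identifies $\mathbf{DM}^{\rm eff}_{\rm gm}$ with a tensor subcategory of $\mathbf{MDM}^{\rm eff}_{\rm gm}$, which contains $\mathbb Z(1)$.

**(K4)** The blow-up square of an snc pair along a smooth centre transversal to the divisor becomes cocartesian in $\mathcal M$ [KS].

By principalization, every blow-up of an snc pair is dominated by a sequence of blow-ups in smooth connected centres having normal crossings with the divisor. We call these *good* blow-ups. Each centre lies in the divisor or is transversal to it, so (K2) or (K4) applies. Chow's lemma and induction on dimension now show that projective snc pairs generate $\mathbf{MDM}^{\rm eff}_{\rm gm}$.

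## 3. Valuation rings

Throughout, $V\supset k$ is a valuation ring whose fraction field $K$ is algebraically closed and of finite transcendence degree over $k$. Its valuation is $v$, its value group is $\Gamma$, and $\Gamma_+=\Gamma_{\ge0}$. The group $\Gamma$ is a $\mathbb Q$-vector space, and $V$ is henselian. By resolution, $V$ is the filtered union of its smooth $k$-subalgebras.

We also allow *$\mathbb Q$-pairs* $\mathcal Y=(Y,E)$, in which $E$ is a positive rational multiple of an effective Cartier divisor. Let $\mathcal Y(V)$ be the set of $y\in Y(V)$ with generic point in $Y^\circ$. For $\gamma\in\Gamma_+$ put
$$w(y)=v(y^*E),\qquad \mathcal Y(V,\gamma)=\{y\in\mathcal Y(V):w(y)\le\gamma\}.$$

Let $h_{\mathcal Y}(\mathcal X)$ be the set of morphisms $X^\circ\to Y^\circ$ that send $\mathcal X(V,\gamma)$ into $\mathcal Y(V,\gamma)$ for all $(V,\gamma)$. By the valuative criterion, for modulus pairs these are the morphisms of the category $\underline{\mathbf M}\mathbf{Sm}$ of [KMSY3].

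Let $\mathcal P$ be the derived category of presheaves of $\mathbb Q$-vector spaces on $\underline{\mathbf M}\mathbf{Sm}$, without transfers. It has the Day convolution $\otimes$ and the sectionwise tensor product $\boxtimes$. Write $\mathbb Q[\mathcal Y]=\mathbb Q[h_{\mathcal Y}]$. There is a colimit-preserving functor, symmetric monoidal for $\otimes$,
$$\operatorname{mot}:\mathcal P\to\mathcal M_{\mathbb Q},\qquad\mathbb Q[\mathcal X]\mapsto M(\mathcal X)_{\mathbb Q}.$$

Choose $f\in V$ with $v(f)=\gamma$. The *stalk* of a presheaf $F$ is
$$F(V,\gamma)=\operatorname{colim}_AF(\operatorname{Spec}A,\operatorname{div}f),$$
where $A$ runs over the smooth subalgebras of $V$ containing $f$. It is independent of $f$, covariant in $\gamma$ and exact in $F$.

**Lemma 3.1.** *The stalk of $h_{\mathcal Y}$ is $\mathcal Y(V,\gamma)$. For a modulus pair, $\mathbb Q[\mathcal Y]\to\mathbb Q_{\rm tr}(\mathcal Y)$ is an isomorphism on stalks. The functor $F\mapsto F(V,-)$, from $\mathcal P$ to $\operatorname{Fun}(\Gamma_+,D(\mathbb Q))$, is symmetric monoidal for Day convolution.*

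*Proof.* A point $y$, and the divisibility expressing $w(y)\le\gamma$, are defined over some $A$. This gives the first claim.

A finite correspondence from $\operatorname{Spec}A[1/f]$ is determined by its fibre over $K$, which is a linear combination of $K$-points. Left properness and admissibility force these points into $\mathcal Y(V,\gamma)$. This gives the second claim.

Finally, $\mathbb Q[\mathcal Y](V,-)$ is free on generators $y\in\mathcal Y(V)$ of degree $w(y)$, and these degrees add under $\otimes$. ∎

**Proposition 3.2.** *The functor $\operatorname{mot}$ inverts stalkwise quasi-isomorphisms. It sends a complex of $\mathbb Q$-linear presheaves with transfers to its class in $\mathcal M_{\mathbb Q}$. In particular, its right adjoint is fully faithful.*

*Proof.* By Lemma 3.1, the derived functor of adding transfers does not change stalks. So it suffices to show that a $\mathbb Q$-linear complex $G$ with transfers and with zero stalks vanishes in $\mathcal M$.

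The Mayer–Vietoris complexes have zero stalks because $V$ is henselian. The complexes of the squares in (K4) have zero stalks by the valuative criterion. Both kinds vanish in $\mathcal M$. After localizing with respect to them, we may assume that $G$ sends these squares to cartesian squares.

We show that $G(\mathcal X)=0$ for connected snc pairs, by induction on $d=\dim X$. By the induction hypothesis, $G$ is invariant under good blow-ups in dimension $d$.

Consider the cofiltered system of smooth alterations $X_i\to X$ with function fields inside a fixed $\overline{k(X)}$. The limit of the underlying spaces is the space of valuation rings of $\overline{k(X)}$ centred on $X$. It is spectral, of Krull dimension at most $d$.

For a quasi-compact open $U$ of this space, take $\operatorname{colim}_iG(U_i,D|_{U_i})$, where $U_i\subset X_i$ has preimage $U$. This defines a sheaf of complexes whose stalks are stalks of $G$. Sheaves on a finite-dimensional spectral space are hypercomplete [CM, Theorem 3.12], so this sheaf is zero. Hence each $a\in H^*G(\mathcal X)$ dies on some alteration $p:X_i\to X$.

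By flattening, there is a sequence of good blow-ups $q:X'\to X$ such that the strict transform of $X_i$ is finite over $X'$. This strict transform is a modulus correspondence $\alpha:(X',q^*D)\to(X_i,p^*D)$ with $p\alpha=\deg(p)\,q$. Thus $q^*a=0$, and so $a=0$. ∎

Let $\mathcal W\subset\mathcal P$ be the localizing subcategory generated by the complexes with zero stalks and the cones of $\mathbb Q[\mathcal X\otimes\square]\to\mathbb Q[\mathcal X]$. It is a $\otimes$-ideal killed by $\operatorname{mot}$. We write $\simeq$ for isomorphism in $\mathcal P/\mathcal W$, and usually omit $\operatorname{mot}$.

A *homotopy* between maps of presheaves of sets $H\to H'$ is a natural map $H(\mathcal X)\to H'(\mathcal X\otimes\square)$ restricting to them at $0$ and $1$. Homotopic maps induce the same map $\mathbb Q[H]\to\mathbb Q[H']$ in $\mathcal P/\mathcal W$.

Let $s$ be the coordinate of $\square$. Scaling the last coordinate by $s$ shows that $H\times h_{\mathcal X\otimes\square}\to H\times h_{\mathcal X}$ is a homotopy equivalence. Since stalks commute with $\boxtimes$, it follows that $\mathcal W$ is also a $\boxtimes$-ideal.

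## 4. Line bundles

Let $\mathcal S=(S,D)$ be a $\mathbb Q$-pair, $\mathcal E$ a vector bundle on $S$, and $\lambda>0$ rational. For $x\in S(V)$, the lattice $x^*\mathcal E$ defines a valuation $v$ on $x^*\mathcal E\otimes K$.

Let $\mathcal E_\lambda(\mathcal X)$ be the set of pairs $(f,e)$, with $f\in h_{\mathcal S}(\mathcal X)$ and $e\in\Gamma(X^\circ,f^*\mathcal E)$, such that
$$-v(e(x))\le\lambda\bigl(w(x)-w(fx)\bigr)\qquad\text{for all }V\text{ and }x\in\mathcal X(V).$$
The fibres of $\mathcal E_\lambda\to h_{\mathcal S}$ are vector spaces. Let $[\mathcal S,\mathcal E]_\lambda\in\mathcal P$ be their direct sum. As in Lemma 3.1, its stalk is
$$\bigoplus_{x\in\mathcal S(V,\gamma)}\{e\in x^*\mathcal E\otimes K:\ -v(e)\le\lambda(\gamma-w(x))\}.$$

A scheme on its own denotes the pair with empty divisor. Put $R_\lambda=[\operatorname{Spec}k,\mathcal O]_\lambda$. This is a commutative algebra for $\otimes$, equal to $\Omega^0_\lambda$ when $\lambda<1$. The definition and the stalk formula give the following properties.

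- **(a)** In $\mathcal P/\mathcal W$, the object $[\mathcal S,\mathcal E]_\lambda$ is exact in $\mathcal E$ and satisfies Nisnevich excision in $S$.
- **(b)** $\mathbb Q[\mathcal S']\otimes[\mathcal S,\mathcal E]_\lambda\simeq[\mathcal S'\otimes\mathcal S,\mathrm{pr}^*\mathcal E]_\lambda$.
- **(c)** Let $L$ be a line bundle, and $\pi:\overline L\to S$ its projective completion, with section at infinity $S_\infty$. Then $L_\lambda=h_{(\overline L,\ \pi^*D+\lambda^{-1}S_\infty)}$.

**Lemma 4.1.** *For a line bundle $L$, the map $[e]\mapsto(1,e,e^2,\dots)$ gives*
$$\mathbb Q[L_\lambda]\simeq\mathbb Q[\mathcal S]\oplus\bigoplus_{1\le i<1/\lambda}[\mathcal S,L^i]_{i\lambda}.$$
*The automorphism $e\mapsto2e$ acts on the $i$-th summand by $2^i$.*

*Proof.* For a presheaf $G$ of commutative monoids over $h_{\mathcal S}$, put $\Phi(G)=\bigoplus_fG_f^{\rm gp}\otimes\mathbb Q$. Iterated bar constructions give
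$$G_f^{\rm gp}\otimes\mathbb Q=\operatorname{colim}_n\widetilde C_*(B^nG_f;\mathbb Q)[-n].$$
So $\Phi(G)$ is built functorially, by colimits and shifts, from the linearizations of the fibre powers of $G$ over $h_{\mathcal S}$. Therefore $\Phi$ sends to an isomorphism in $\mathcal P/\mathcal W$ any homomorphism that is a homotopy equivalence of presheaves of sets over $h_{\mathcal S}$.

Let $G$ be the multiplicative monoid of polynomials $1+\sum a_i\tau^i$ with $a_i\in(L^i)_{i\lambda}$. On stalks, the Newton polygon shows that $G$ is fibrewise free on the elements $1-e\tau$ with $0\ne e\in L_\lambda$. Thus $\Phi(G)\simeq\mathbb Q[L_\lambda]/\mathbb Q[\mathcal S]$.

Let $\overline G$ be the quotient obtained by discarding the terms with $i\lambda\ge1$. The map $g\mapsto-\tau g'/g$ identifies it fibrewise with $\bigoplus_{1\le i<1/\lambda}(L^i)_{i\lambda}$, and sends $1-e\tau$ to $(e,e^2,\dots)$.

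Finally, $G\to\overline G$ is a homotopy equivalence over $h_{\mathcal S}$. The homotopy multiplies $a_i$ by $s$ whenever $i\lambda\ge1$. It respects the pole bounds, since $-v(s)\le i\lambda\max(0,-v(s))$ for these $i$. ∎

In particular,
$$\mathbb Q[\mathbf P^1,\lambda^{-1}\infty]=\mathbb Q[R_\lambda]\simeq\mathbb Q\oplus\bigoplus_{1\le i<1/\lambda}R_{i\lambda}.\tag{4.1}$$

The inclusion $\mathcal O(-1)\subset\mathcal O^m$ on $\mathbf P^{m-1}$ gives a map $\mathcal O(-1)_\lambda\to R_\lambda^m$. On stalks it is a bijection on nonzero vectors. Hence
$$\mathbb Q[R_\lambda]^{\boxtimes m}=\mathbb Q[R_\lambda^m]\simeq\mathbb Q\oplus\bigoplus_{1\le i<1/\lambda}[\mathbf P^{m-1},\mathcal O(-i)]_{i\lambda}.\tag{4.2}$$

Expand the left side using (4.1), and compare the summands on which scaling by $2$ has eigenvalue $2$. We find that the natural map is an isomorphism
$$[\mathbf P^{m-1},\mathcal O(-1)]_\lambda\simeq R_\lambda^{\oplus m}\qquad(\lambda\in\mathbb I).\tag{4.3}$$

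## 5. Differential forms as Tate twists

Fix $\lambda\in\mathbb I$. The next lemma is a variant of results of [KM] and [Ko]. By (K3), the pair $\mathbb G=(\mathbf P^1,0+\infty)$ has motive $\mathbb Z\oplus\mathbb Z(1)[1]$. Let $y$ be its coordinate.

**Lemma 5.1.** *The sheaf $\Omega^q_\lambda$ has transfers, and for snc pairs*
$$\operatorname{RHom}(M(\mathcal X),\Omega^q_\lambda)=R\Gamma\bigl(X,\Omega_X^q(\log D)(\lfloor\lambda D\rfloor)\bigr).$$
*Right multiplication by $d\log y$ gives $\Omega^{q-1}_\lambda\cong\underline{\operatorname{Hom}}(\mathbb Z(1)[1],\Omega^q_\lambda)$, where $\Omega^{-1}_\lambda=0$.*

*Proof.* Absolute forms on smooth schemes have transfers, given by traces [KSY, Appendix A]. We check the pole bound at the local ring $W$ of a generic point of $D$. Over a discrete valuation ring $W'$ dominating $W$ in a finite field extension, a correspondence to an snc pair $(Y,E)$ becomes a combination of points of $Y(W')$ with $v(E)\le v(D)$. Each point respects the bound. This suffices, because $\Omega^1_{W'}(\log)=W'\otimes\Omega^1_W(\log)$ in characteristic zero.

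Next we prove invariance of cohomology under a good blow-up $\pi$ with centre in $|D|$. Locally the centre is $H_1\cap\dots\cap H_c$, where the $H_j$ are coordinate divisors compatible with $D$. For this step we allow components of the logarithmic boundary to have multiplicity zero in $D$.

Suppose that all $H_j$ lie in the boundary. Then the logarithmic forms upstairs are pulled back from $X$, and
$$\lfloor\lambda\pi^*D\rfloor=\pi^*\lfloor\lambda D\rfloor+mZ,\qquad0\le m<c,$$
where $Z$ is the exceptional divisor. Invariance follows from $R\pi_*\mathcal O(mZ)=\mathcal O$.

If $H=H_j$ is not in the boundary, use the residue sequence
$$0\to\Omega^q(\log D)\to\Omega^q(\log(D+H))\to\Omega_H^{q-1}(\log D|_H)\to0,$$
twisted by $\lfloor\lambda D\rfloor$, and its analogue on the blow-up. Induction on the number of such $H_j$ proves invariance.

By (K2), the stated cohomology is therefore the Mayer–Vietoris localization of $\Omega^q_\lambda$. It is cube invariant because $\lfloor\lambda\rfloor=0$ and $\Omega^1_{\mathbf P^1/k}(\log\infty)=\mathcal O(-1)$. The last claim follows in the same way from $\Omega^1_{\mathbf P^1/k}(\log(0+\infty))=\mathcal O\cdot d\log y$. ∎

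**Theorem 5.2.** *Multiplication by $d\log y$ is an isomorphism $\Omega^q_\lambda(1)[1]\to\Omega^{q+1}_\lambda$ for $q\ge0$.*

*Proof.* Write $R=R_\lambda$.

**Step 1. In $\mathcal M_{\mathbb Q}$, the fibre $I$ of multiplication $R\otimes R\to R$ is isomorphic to $R(1)[1]$ as an $R$-module.**

Write a vector of $\mathcal O_{\mathbf P^1}(-1)\subset\mathcal O^2$ as $(a,z)$, lying over $y=z/a$. Put
$$G_1=[\mathbf P^1,\mathcal O(-1)]_\lambda,\qquad G_3=[\mathbf P^1,\mathcal O]_\lambda .$$
Let $G_0\subset G_1$ and $G_2\subset G_3$ be the sums of the fibres over the subpresheaf of sets $R\subset h_{\mathbf P^1}$. The coordinate $z$ gives a square of presheaves of $R$-modules
$$\begin{array}{ccc}G_0&\subset&G_1\\ \downarrow&&\downarrow\\ G_2&\subset&G_3.\end{array}$$
A point $y\notin R(V,\gamma)$ specializes to $\infty$, where $z$ trivializes $\mathcal O(-1)$. So $G_1/G_0\to G_3/G_2$ is an isomorphism on stalks, and the square is cocartesian in $\mathcal M_{\mathbb Q}$.

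The $R$-linear automorphism $\theta:(y,a,z)\mapsto(2y,a/2,z)$ acts on the square. On $G_0$, the stalk condition is $-v(a)\le\lambda\gamma-\max(0,-v(y))$. Hence $G_0\simeq R\otimes\mathbb Q[R]$, by (b). Using (4.1), (4.3) and (K3), we obtain the following decompositions, with $1\le j<1/\lambda$.

| Object | Decomposition in $\mathcal M_{\mathbb Q}$ | Action of $\theta$ on the summands |
|---|---|---|
| $G_0$ | $R\oplus\bigoplus_jR\otimes R_{j\lambda}$ | $1/2$ and $2^{j-1}$ |
| $G_1$ | $R\oplus R$, via $(a,z)$ | $1/2$ and $1$ |
| $G_2=R\boxtimes\mathbb Q[R]$ | $R\oplus\bigoplus_jR\boxtimes R_{j\lambda}$ | $1$ and $2^j$ |
| $G_3$ | $R\oplus R(1)[2]$ | $1$ |

Invert $\theta-c$ for the finitely many eigenvalues $c\ne1$. This gives a cocartesian square of $R$-modules with vertices $R\otimes R$, $R$, $R$ and $R\oplus R(1)[2]$.

The $\theta$-invariant coordinate $z$ maps the whole square to $R$. On the four vertices it is multiplication, the identity, the identity and the projection. Taking fibres gives $I[1]\cong R(1)[2]$.

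**Step 2. The cotangent complex in $\mathcal M_{\mathbb Q}$.**

The cotangent complex $\mathbb L_R$ is the module of derived indecomposables of the augmented $R$-algebra $R\otimes R$ [Lu, §7.3]. Its formation commutes with colimit-preserving symmetric monoidal functors.

By (K3), the symmetry acts trivially on $\mathbb Q(1)^{\otimes2}$. So $\operatorname{Sym}^n_RI=0$ for $n\ge2$, and $\operatorname{Sym}_RI\to R\otimes R$ is an isomorphism. Hence $\mathbb L_R\cong I$, and
$$\textstyle\bigwedge^q_R\mathbb L_R\cong R(q)[q]\quad\text{in }\mathcal M_{\mathbb Q}.\tag{5.1}$$

**Step 3. The cotangent complex in $\mathcal P$.**

The derivation $d:R\to\Omega^1_\lambda$ gives $R$-linear maps $\bigwedge^q_R\mathbb L_R\to\Omega^q_\lambda$ in $\mathcal P$. We show that they are isomorphisms on stalks.

Since $V^\times$ is divisible, there is a homomorphism $\Gamma\to K^\times$, $\gamma\mapsto\pi_\gamma$, with $v(\pi_\gamma)=\lambda\gamma$. Identify functors on $\Gamma_+$ with graded modules over $B_0=\mathbb Q[u^\gamma:\gamma\in\Gamma_+]$. The stalk of $R$ becomes the monoid algebra
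$$B=V[\zeta^\gamma:\gamma\in\Gamma_+],\qquad u^\gamma=\pi_\gamma\zeta^\gamma .$$

The monoid $\Gamma_+$ is a filtered union of finitely generated free monoids, by Perron's algorithm. So $B_0\subset B$ are ind-smooth domains over $\mathbb Q$. The map $B\otimes_{B_0}\Omega^1_{B_0}\to\Omega^1_B$ is a generically injective map of flat modules, hence injective. Thus $\mathbb L_{B/B_0}=\Omega^1_{B/B_0}$.

Let $\Gamma_\gamma$ be the convex subgroup generated by $\gamma$. The degree $\gamma$ part of $\Omega^1_{B/B_0}$ is $\zeta^\gamma\Theta_\gamma$, where
$$\Theta_\gamma=\bigl(\Omega^1_V\oplus(V\otimes\Gamma_\gamma)\bigr)\big/\langle d\pi_\delta+\pi_\delta\otimes\delta:\ 0\le\delta\le\gamma\rangle$$
and $1\otimes\delta$ stands for $d\log\zeta^\delta$.

Under $1\otimes\delta\mapsto-d\log\pi_\delta$, this is the usual presentation of the logarithmic differentials of $V$ for the monoid $V\cap V[1/f]^\times$, where $v(f)=\gamma$. Logarithmic differentials commute with filtered colimits. So $\Theta_\gamma=\operatorname{colim}\Omega^1_A(\log f)$, over the cofinal family of $A$ for which $(A,\operatorname{div}f)$ is snc. In particular $\Theta_\gamma$ is flat over $V$, and
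$$\Omega^q_\lambda(V,\gamma)=\pi_\gamma^{-1}\textstyle\bigwedge_V^q\Theta_\gamma .$$

It remains to show that the derived exterior powers over $B$ can be computed degreewise over $V$. Graded $B$-modules are functors from $\Gamma_+$ to $V$-modules, and $\otimes_B$ is Day convolution. Our functor $\Theta$ factors through the ordered set of subgroups $\Gamma_\gamma$.

The functors that factor in this way are generated under colimits and shifts by
$$U_\delta=\operatorname{colim}_N\zeta^{\delta/N}B\qquad(\delta\in\Gamma_+).$$
The value of $U_\delta$ at $\gamma$ is $V$ if $\delta\in\Gamma_\gamma$, and zero otherwise. We have $U_\delta\otimes^L_BU_\epsilon=U_{\delta+\epsilon}$, which is also their degreewise tensor product. So, on all such functors, the natural symmetric map from $\otimes_B^L$ to the degreewise $\otimes_V^L$ is an isomorphism. This proves Step 3.

**Step 4.** By Step 3, Proposition 3.2 and (5.1), there is an $R$-linear isomorphism $R(q)[q]\cong\Omega^q_\lambda$ in $\mathcal M_{\mathbb Q}$. By Lemma 5.1, the $R$-linear maps between these objects form the line
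$$\operatorname{Hom}(\mathbb Q(q)[q],\Omega^q_\lambda)=k\cdot d\log y_1\wedge\dots\wedge d\log y_q .$$
So the displayed generator is an isomorphism for every $q$. The theorem follows. ∎

## 6. Generation

Let $\mathcal C\subset\mathcal M_{\mathbb Q}$ be the thick subcategory generated by the $\mathbb Q(q)$ and the $R_\lambda(q)$, for $q\ge0$ and $\lambda\in\mathbb I$. Its objects are compact in $\mathcal M_{\mathbb Q}$, by (4.1).

**Proposition 6.1.** *Let $P$ be a smooth projective split toric variety, and $D$ an effective invariant $\mathbb Q$-divisor. Then $\mathbb Q[P,D]\in\mathcal C$. Moreover $[(P,D),L]_\lambda\in\mathcal C$ for every line bundle $L$ and every $\lambda\in\mathbb I$.*

*Proof.* The second claim follows from the first, applied to the toric variety $\overline L$, by (c) and Lemma 4.1. To prove the first, we begin with a special case of the second.

**Step 1. We have $[\mathbf P^m,\mathcal O(j)]_\lambda\in\mathcal C$.**

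Suppose that $[S,L]_\lambda\in\mathcal C$, and consider $[S\times\mathbf P^1,L(a)]_\lambda$. For $a=0$ it is $[S,L]_\lambda\otimes M(\mathbf P^1)$. For $a=-1$, its natural map to $[S,L]_\lambda^{\oplus2}$ is an isomorphism. Indeed, by (a) this can be checked where $L$ is trivial, and there it follows from (b) and (4.3). The sequences
$$0\to\mathcal O(a-1)\to\mathcal O(a)^2\to\mathcal O(a+1)\to0$$
then show that it lies in $\mathcal C$ for all $a$.

This treats all line bundles on $(\mathbf P^1)^m$. On stalks, $[\mathbf P^m,\mathcal O(j)]_\lambda$ is the module of $\mathfrak S_m$-coinvariants of $[(\mathbf P^1)^m,\mathcal O(j,\dots,j)]_\lambda$. Hence it is a direct summand of that object.

**Step 2. Reduction to piecewise linear functions.**

Let $T$ be the torus and $\Xi$ its character lattice. A point $x\in T(K)$ defines a linear map $\ell_x:\Xi_{\mathbb Q}\to\Gamma$, $m\mapsto-v(x^m)$. We have $w(x)=\varphi(\ell_x)$, where $\varphi\ge0$ is a function on $\operatorname{Hom}(\Xi,\mathbb R)$ that is rational linear on each cone of a rational fan. Every such $\varphi$ arises from some $(P,D)$.

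Let $C(\varphi)$ be the quotient of $\mathbb Q[P,D]$ by the span of the maps landing in $P\setminus T$. Its stalk has basis
$$\{x\in T(K):\varphi(\ell_x)\le\gamma\}.$$
So $C(\varphi)$ is independent of $P$ up to $\simeq$. For finitely many functions we use a common $P$, and then $\varphi\ge\varphi'$ gives a map $C(\varphi)\to C(\varphi')$.

The filtration by orbits expresses $\mathbb Q[P,D]$ as an iterated extension of objects $C(\varphi)$, for various tori. So it suffices to prove that $C(\varphi)\in\mathcal C$. For a rational polytope $\Delta\subset\Xi_{\mathbb R}$ containing $0$, let $C(\Delta)$ correspond to $\varphi(\ell)=\max_\Delta\ell$.

**Step 3. Simplices.**

Let $\Delta=\operatorname{conv}(0,r_1e_1,\dots,r_je_j)$, where $e_1,\dots,e_n$ is a basis of $\Xi$ and $r_i\in\mathbb Q_{>0}$. Put $A_r=\mathbb Q[R_{1/r}]/\mathbb Q[0]$. Comparing stalks gives
$$C(\Delta)\simeq(A_{r_1}\boxtimes\dots\boxtimes A_{r_j})\otimes\bigl(\mathbb Q[\mathbf P^1]/\mathbb Q[\{0,\infty\}]\bigr)^{\otimes(n-j)}.$$
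The second factor is a Tate motive.

Choose $r$ to be an integer multiple of each $r_i$. By (4.1), each $A_{r_i}$ is a summand of $A_r$ in $\mathcal P/\mathcal W$. So the first factor is a summand of $\mathbb Q[R_{1/r}]^{\boxtimes j}$. This lies in $\mathcal C$ by (4.2) and Step 1.

**Step 4. Polytopes.**

Given $\Delta\ni0$, take the fan of cones over its faces not containing $0$, and refine it to a regular fan. This writes $\Delta=\bigcup\Delta_i$, where all intersections $\Delta_J=\bigcap_{i\in J}\Delta_i$, $J\ne\emptyset$, are as in Step 3. It suffices to show that
$$0\to C(\Delta)\to\bigoplus_iC(\Delta_i)\to\bigoplus_{i<j}C(\Delta_i\cap\Delta_j)\to\cdots$$
is exact on stalks.

Fix $x$ and $\gamma$. Put $\Delta_\emptyset=\Delta$ and $U=\{m\in\Xi_{\mathbb Q}:\ell_x(m)>\gamma\}$. The point $x$ contributes to the term $J$ exactly when $\Delta_J\cap U=\emptyset$. The complex with one generator for every $J$ is exact. So we must prove exactness of its quotient spanned by the $J$ with $\Delta_J\cap U\ne\emptyset$.

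If there are such $J$, choose a point in each nonempty $\Delta_J\cap U$, and let $\Sigma$ be the convex hull of these points. Its rational points lie in $U$. So the rational polytope $\Sigma\cap\Delta_J$ is nonempty exactly when $\Delta_J\cap U$ is. The quotient is therefore the augmented cochain complex of the nerve of a closed convex cover of $\Sigma$. It is exact by the nerve theorem.

**Step 5. General functions.**

Adding a large multiple of the support function of an ample divisor makes $\varphi$ convex. So $\varphi=\psi-\max_im_i$, with $\psi$ convex and the $m_i$ linear. Then $\varphi=\min_i\varphi_i$, where each $\varphi_i=\psi-m_i\ge0$ is convex. The finite complex
$$\cdots\to\bigoplus_{i<j}C(\max(\varphi_i,\varphi_j))\to\bigoplus_iC(\varphi_i)\to C(\varphi)\to0$$
is exact on stalks. Step 4 applies to all terms before $C(\varphi)$. ∎

**Proposition 6.2.** *For every projective snc pair $\mathcal X$ and every $\lambda\in\mathbb I$, we have $M(\mathcal X)\otimes R_\lambda\in\mathcal C$.*

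*Proof.* This object is compact. By Neeman's theorem, it suffices to show that $\operatorname{RHom}(M(\mathcal X)\otimes R_\lambda,F)=0$ whenever $F\in\mathcal M_{\mathbb Q}$ is right orthogonal to $\mathcal C$.

Represent $F$ in $\mathcal P$ by a K-injective complex, and put
$$G(\mathcal U)=\operatorname{Hom}^\bullet([\mathcal U,\mathcal O]_\lambda,F).$$
This is a complex of $\mathcal O(U)$-modules. It is functorial for morphisms of schemes with pulled-back divisors. For an snc pair $\mathcal Y$, it sheafifies to a complex $\mathcal G_{\mathcal Y}$ of $\mathcal O$-modules on $Y_{\rm Nis}$.

For a vector bundle $\mathcal E$, the presheaf $U\mapsto\operatorname{Hom}^\bullet([\mathcal U,\mathcal E^\vee]_\lambda,F)$ satisfies Nisnevich excision by (a). Its sheafification is $\mathcal G_{\mathcal Y}\otimes\mathcal E$. Thus
$$R\Gamma(Y,\mathcal G_{\mathcal Y}\otimes\mathcal E)=\operatorname{RHom}([\mathcal Y,\mathcal E^\vee]_\lambda,F).$$
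Our goal is to show that $R\Gamma(X,\mathcal G_{\mathcal X})=0$.

If $\mathcal Y$ is smooth projective toric, the displayed complex vanishes for line bundles, by Proposition 6.1. So its left side vanishes for all perfect complexes $\mathcal E$. Taking $\mathcal E=i_*\mathcal O_X$, for a closed immersion $i:X\to Y$, gives
$$R\Gamma(X,Li^*\mathcal G_{\mathcal Y})=0.\tag{6.1}$$

**A toric resolution of $\mathcal X$.** Write $D=\sum n_jD_j$. Embed $X$ in a product $Q$ of projective spaces, in such a way that each $\mathcal O(D_j)$ extends to a line bundle $L_j$ on $Q$. The canonical sections embed $X$ in the total space $P_0$ of $\bigoplus L_j$. Then $D$ is the pullback of $\sum n_j\{t_j=0\}$, where the $t_j$ are the fibre coordinates.

Every coherent sheaf on $P_0$ is a quotient of a finite sum of line bundles from $Q$. Killing homotopy groups step by step gives a free simplicial resolution $\mathcal A_\bullet\to\mathcal O_X$ by $\mathcal O_{P_0}$-algebras. Here $\mathcal A_0=\mathcal O_{P_0}$, and each $\mathcal A_n$ is the symmetric algebra of such a finite sum.

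Put $P_n=\operatorname{Spec}\mathcal A_n$, with the divisor pulled back from $P_0$. There are compatible closed immersions $i_n:X\to P_n$. Each pair $P_n$ is open in a smooth projective toric pair, and $X$ is proper. So (6.1) gives $R\Gamma(X,Li_n^*\mathcal G_{P_n})=0$.

Since $R\Gamma(X_{\rm Nis},-)$ commutes with colimits, it remains to prove that
$$\operatorname{colim}_{[n]\in\Delta^{\rm op}}Li_n^*\mathcal G_{P_n}\to\mathcal G_{\mathcal X}\tag{6.2}$$
is an isomorphism.

**The local calculation.** Let $B$ be the henselian local ring at a point of $X_{\rm Nis}$. Let $A_n$ be the corresponding henselian local ring of $P_n$. Let $t$ denote local equations of those divisors $\{t_j=0\}$ that pass through the point. All these rings are ind-smooth over $k[t]$.

Extend $G$ to ind-smooth $k[t]$-algebras by filtered colimits. The stalk of (6.2) is obtained by applying the functor
$$(A\to B)\mapsto G(A)\otimes^L_AB$$
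to $A_\bullet\to B$. Functors preserve simplicial homotopies. So it suffices to show that $A_\bullet\to B$ is a simplicial homotopy equivalence of $k[t]$-algebras over $B$.

Lifting étale coordinates gives a $k[t]$-algebra section $B\to A_0$. It identifies $A_0$ with a henselization of $B[z]$, where $z=(z_1,\dots,z_c)$ are local equations of $X$. Choose a free simplicial resolution $C_\bullet$ of $B$ over $B[z]$, of finite type in each degree.

Free resolutions are unique up to homotopy. Over $A_0$, this shows that $\mathcal A_\bullet\otimes A_0$ is homotopy equivalent to $C_\bullet\otimes_{B[z]}A_0$. Over $B$, it shows that $C_\bullet$ is homotopy equivalent to $B$.

Now henselize all these algebras at the preimage of the maximal ideal of $B$. We obtain homotopy equivalences
$$A_\bullet\sim(C_\bullet\otimes_{B[z]}A_0)^h=C_\bullet^h\sim B,$$
as required. ∎

For $M\in\mathcal M$, put $N(M)=\operatorname{fib}(M\to\iota\omega M)$. For a proper snc pair, (K3) gives
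$$N(\mathcal X):=N(M(\mathcal X))=\operatorname{fib}\bigl(M(X,D)\to M(X,D_{\rm red})\bigr).$$
Put $N_n=N(\mathbf P^1,n\infty)$. The argument of the next lemma is that of [Ma2, §§3–4].

**Lemma 6.3.** *The object $N(\mathcal X)$ lies in the thick tensor ideal of $\mathcal M$ generated by the $N_n$, for $n$ among the multiplicities of $D$. It is uniquely divisible.*

*Proof.* Lower one multiplicity at a time, writing $D=D'+nZ$. For $U$ étale over $X$, the cone of $M(U,D'+nZ)\to M(U,D'+Z)$ satisfies Nisnevich excision. It vanishes if $U$ misses $Z$.

By [KS, Lemma 8], for all small Zariski opens $U$, the immersions $Z_U\subset U$ and $Z_U\times0\subset Z_U\times\mathbf A^1$ have a common étale neighbourhood compatible with $D'$. For such $U$, excision identifies the cone with $M(Z_U,D'|_{Z_U})\otimes N_n[1]$. Mayer–Vietoris proves the first claim.

For the second, we recall why each $m\ge2$ is invertible on $N_n$ [Ma2, Proposition 3.1]. Let $g$ be the truncation of $(1-x\tau)^{1/m}$ modulo $\tau^n$. The inverse roots of
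$$(1-s)g^m+s(1-x\tau)$$
define a correspondence $(\mathbf P^1,n\infty)\otimes\square\to(\mathbf P^1,n\infty)$, by the pole estimate in Lemma 4.1. So the identity of $N_n$ is $m$ times the endomorphism defined by $g$. ∎

**Proof of Theorem A(1) and (2).** By (4.1) and Lemma 6.3, we have $N_n\cong\bigoplus_{0<i<n}R_{i/n}$ in $\mathcal M$. Thus each $R_\lambda$, $\lambda\in\mathbb I$, is geometric and is killed by $\omega$. Together with Theorem 5.2, this proves (1) and shows that $\Omega^q_\lambda\in\mathcal N$.

Let $\mathcal X$ be a proper snc pair. Choose $\lambda\in\mathbb I$ with $\lambda\le1/n$ for every multiplicity $n$ of $D$. Put $\overline R=\operatorname{fib}(\mathbb Q\to R_\lambda)$.

The objects $N\in\mathcal M_{\mathbb Q}$ for which $\overline R^{\otimes m}\otimes N\to N$ is zero for some $m$ form a thick tensor ideal. This ideal contains every $R_\lambda$-module, and so every $R_\mu$ with $\mu\ge\lambda$. By Lemma 6.3 it contains $N(\mathcal X)$.

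Hence $N(\mathcal X)$ is a summand of $\operatorname{cone}(\overline R^{\otimes m}\to\mathbb Q)\otimes N(\mathcal X)$ for some $m$. The latter is an iterated extension of the objects
$$R_\lambda\otimes\overline R^{\otimes j}\otimes N(\mathcal X),\qquad0\le j<m.$$
These lie in $\mathcal C$ by Proposition 6.2, since projective snc pairs generate $\mathbf{MDM}^{\rm eff}_{\rm gm}$. Thus $N(\mathcal X)\in\mathcal C$.

The exact functor $N(-)$ kills $\mathbb Q(q)$, and it fixes both $\Omega^q_\lambda$ and $N(\mathcal X)$. So $N(\mathcal X)$ lies in the thick subcategory generated by the $\Omega^q_\lambda$. The same follows for $N(M)$, for every geometric $M$. If $\omega M=0$, then $M=N(M)$. This proves (2). ∎

## 7. Morphisms

The sheaves $\Omega^q_\lambda$ carry the differential $d$, left multiplication by $\Omega_k^\bullet$, and inclusions for increasing $\lambda$. All of these commute with transfers. They define the functor $\rho$.

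For a dg module $C$, write $C\langle t\rangle^q=C^{q+t}$. Lemma 5.1 gives
$$\rho(M(\mathcal X))_\lambda=R\Gamma\bigl(X,\Omega^\bullet_X(\log D)(\lfloor\lambda D\rfloor)\bigr),\qquad\rho(M(1)[1])=\rho(M)\langle-1\rangle.\tag{7.1}$$

**Proof of Theorem A(3).** Write $\lambda=a/n$. By (4.1), the section $x^a$ identifies $\Omega^0_\lambda$ with the summand of $M(\mathbf P^1,n\infty)$ on which $x\mapsto2x$ acts by $2^a$.

The sheaf $\Omega^q_{\mathbf P^1}(\log\infty)(\lfloor\mu n\rfloor\infty)$ has no higher cohomology. The $2^a$-eigenspace of its sections is zero if $\mu<\lambda$. If $\mu\ge\lambda$, it is
$$\Omega^q_k\cdot x^a\ \oplus\ \Omega_k^{q-1}\cdot d(x^a).$$
So $\rho(\Omega^0_\lambda)=\Pi_{0,\lambda}$. By Theorem 5.2 and (7.1), $\rho(\Omega^q_\lambda)=\Pi_{q,\lambda}$, with the identity as generator.

By Yoneda's lemma, $\operatorname{RHom}(M,N)\to\operatorname{RHom}(\rho N,\rho M)$ is an isomorphism for $N=\Omega^q_\lambda$. By (2), it is an isomorphism for all $N\in\mathcal N$. This proves (3).

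Finally, $\operatorname{RHom}(\mathcal N,\iota\mathbf{DM}^{\rm eff}_{\rm gm})=0$ by adjunction. So $M\mapsto(\iota\omega M\to N(M)[1])$ is an equivalence onto the category of arrows from objects of $\iota\mathbf{DM}^{\rm eff}_{\rm gm}$ to objects of $\mathcal N$. Its inverse takes fibres. Applying (3) gives the description by triples. ∎

**Proof of Corollary C.** We must show that $M\to\underline{\operatorname{Hom}}(\mathbb Z(1),M(1))$ is an isomorphism. Twisting preserves compact objects, so both sides commute with sums. By Theorem A, it suffices to treat $M\in\iota\mathbf{DM}^{\rm eff}_{\rm gm}$ and $M=\Omega^q_\lambda$. The first case follows from (K3) and Voevodsky's cancellation theorem [Vo]. The second follows from Lemma 5.1 and Theorem 5.2. ∎

**Proof of Theorem B.** Put $t=r-s$ and $m=n+t$. Consider the triangle $N(\mathcal Y)\to M(\mathcal Y)\to\iota M(Y^\circ)$. By Theorem A(3) and (7.1), it suffices to prove
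$$\operatorname{RHom}\bigl(\rho N(\mathcal Y),\rho M(\mathcal X)\langle t\rangle\bigr)\cong R\Gamma(X\times Y,\mathcal K)[2n-2+t].\tag{7.2}$$
Here we allow $\mathbb Z$-graded dg modules. This does not change the morphisms in question, since the $\Pi_{q,\lambda}$ remain projective.

We have $\rho N(\mathcal Y)_\lambda=R\Gamma(Y,\mathcal Q_\lambda)$, where
$$\mathcal Q_\lambda=\Omega^\bullet_Y(\log E)\otimes\mathcal O(\lfloor\lambda E\rfloor)/\mathcal O .$$
Also put
$$\mathcal T_\lambda=\mathcal O(-E_{\rm red})/\mathcal O(-E_{\rm red}-\lfloor\lambda E\rfloor),\qquad\mathcal Q'_\lambda=\Omega_Y^\bullet(\log E)\otimes\mathcal T_\lambda .$$
Steps 1 and 2 take place in the derived category of the abelian category of dg $\Omega_k^\bullet$-modules.

**Step 1. Duality.** Applying $\rho$ to the fundamental class $\mathbb Z(n)[2n]\to M(Y)$ gives a trace
$$R\Gamma(Y,\Omega_Y^\bullet)\to\Omega_k^\bullet\langle-n\rangle[-n].$$
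It is split surjective, because the class of a closed point has nonzero degree.

The wedge product maps $\mathcal Q'_\lambda\otimes\mathcal Q_\lambda$ to $\Omega_Y^\bullet(\log E)\otimes\mathcal O(E)/\mathcal O(-E_{\rm red})$. Follow it by the boundary map, the inclusion $\Omega_Y^\bullet(\log E)(-E_{\rm red})\subset\Omega_Y^\bullet$, and the trace. This gives pairings, compatible with change of $\lambda$,
$$R\Gamma(\mathcal Q'_\lambda)\otimes^L_{\Omega_k^\bullet}R\Gamma(\mathcal Q_\lambda)\to\Omega_k^\bullet\langle-n\rangle[1-n].$$

We claim that they are perfect. This can be checked after forgetting $d$, since that functor is conservative and preserves tensor products and internal Homs.

The sheaves involved are flat over $\Omega_k^\bullet$, and reduction modulo $\Omega_k^{>0}$ replaces absolute forms by forms over $k$. The reductions of both factors have finite-dimensional cohomology. So both factors are perfect complexes, by the graded Nakayama lemma.

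The reduced trace is a nonzero functional on $H^n(Y,\Omega^n_{Y/k})$. Hence it is Serre's trace, up to a unit of $H^0(Y,\mathcal O)$. The reduced pairing is then Serre duality on the divisor $\lfloor\lambda E\rfloor$. Another application of Nakayama's lemma proves the claim.

**Step 2. Fixed $\lambda$ and $\mu$.** Put
$$\mathcal B_{\lambda,\mu}=\Omega^\bullet_{X\times Y}(\log(D+E))\otimes\bigl(\mathcal O_X(\lfloor\mu D\rfloor)\otimes_k\mathcal T_\lambda\bigr).$$
Čech complexes of affine covers give the Künneth formula
$$\rho M(\mathcal X)_\mu\otimes^L_{\Omega_k^\bullet}R\Gamma(\mathcal Q'_\lambda)=R\Gamma(\mathcal B_{\lambda,\mu}).$$

The dg module $\Omega_k^\bullet$ has a resolution whose $j$-th term is free on one generator of degree $j$. So $\operatorname{RHom}(\Omega_k^\bullet,C\langle m\rangle)$ is the total complex of $C^m\to C^{m+1}\to\cdots$.

The complex $\mathcal B_{\lambda,\mu}$ is exact, by the argument of [BS] and [IY]. Indeed, filter $\mathcal T_\lambda$ by quotients $\mathcal O(-H)/\mathcal O(-H-Z)$, where $H\ge E_{\rm red}$ is supported on $|E|$ and $Z$ is a component of $E$. Let $z$ be a local coordinate defining $Z$. On the corresponding graded piece, contraction with $z\partial_z$ is a null-homotopy of multiplication by $\operatorname{ord}_ZH\ne0$.

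Combining these facts with Step 1 gives
$$\operatorname{RHom}\bigl(R\Gamma(\mathcal Q_\lambda),\rho M(\mathcal X)_\mu\langle t\rangle\bigr)=R\Gamma(\mathcal B_{\lambda,\mu}^{\ge m})[m+n-1]=R\Gamma(\mathcal B^{<m}_{\lambda,\mu})[m+n-2].\tag{7.3}$$
The last two terms denote hypercohomology.

**Step 3. Varying $\lambda$.** If $E$ is reduced, both sides of (7.2) vanish. Otherwise, let $\lambda_1<\dots<\lambda_l$ be the jumps of $\lfloor\lambda E\rfloor$ in $\mathbb I$. The functor $\rho N(\mathcal Y)$ is left Kan extended from this finite chain.

So the left side of (7.2) is the fibre of a difference map. Its source is the sum of the complexes (7.3) for $(\lambda,\mu)=(\lambda_i,\lambda_i)$, and its target is their sum for $(\lambda_i,\lambda_{i+1})$. With $\mathcal O_i=\mathcal O_X(\lfloor\lambda_iD\rfloor)$, it is induced by the difference map
$$\bigoplus_{i\le l}\mathcal O_i\otimes_k\mathcal T_{\lambda_i}\longrightarrow\bigoplus_{i<l}\mathcal O_{i+1}\otimes_k\mathcal T_{\lambda_i}.$$

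On affine opens, split the surjections between the $\mathcal T_{\lambda_i}$ as $k$-vector spaces, writing $\mathcal T_{\lambda_i}=W_1\oplus\dots\oplus W_i$. On the $W_j$-component, the map is $(a_i)_{i\ge j}\mapsto(a_i-a_{i+1})_i$. It is therefore surjective, with total kernel $\bigoplus_j\mathcal O_j\otimes_kW_j$.

Now
$$W_j\oplus\dots\oplus W_l=\mathcal O(-\lceil\lambda_jE\rceil)/\mathcal O(-E).$$
Moreover, $\lceil\lambda E\rceil$ is constant on $(\lambda_{j-1},\lambda_j]$, where $\lambda_0=0$, and it equals $E$ for $\lambda>\lambda_l$. Hence the kernel is $\mathcal J$. Since $m+n-2=2n-2+t$, this proves (7.2). ∎
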